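\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\begin{document}
\def\R{\mathbb R}
\def\Z{\mathbb Z}

\title[Magnetic flows with infinitely many Zoll speeds]
{Magnetic flows with infinitely many Zoll speeds in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A speed is called Zoll for a magnetic system on a closed oriented surface of positive genus if all trajectories with that speed are closed. We classify the smooth systems that have infinitely many Zoll speeds. Either the curvature and the magnetic field are both constant, or the surface is a flat torus and the field belongs to an explicit family described by Kepler's equation. For infinite sets of speeds in positive genus, this solves the problem of Asselle--Lange and Asselle--Benedetti of deciding which sets force rigidity: the only exceptions occur on the torus, and they are the subsets of rescaled copies of the zero set of the Bessel function $J_1$.
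\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented surface of genus at least one. A {\it magnetic system} on $M$ consists of a smooth Riemannian metric $g$ and a smooth function $b$. A charged particle moving with speed $r>0$ traces a curve of geodesic curvature $sb$, where $s=1/r$. Parametrized by arc length, these curves define a flow $\varphi^s_t$ on the unit tangent bundle $SM$. We call $r$ a {\it Zoll speed} if the orbits of this flow are those of a smooth free circle action. In positive genus this is the same as asking that all orbits be closed \cite{AL}.

The system is {\it homogeneous} if $b$ and the Gaussian curvature $K$ are constant. Its Zoll speeds are then those with $K+s^2b^2>0$, and they fill an interval if $b\neq0$. A single Zoll speed is far from forcing homogeneity. There are infinite-dimensional families of examples on the torus, due to Asselle, Benedetti and Berti \cite{ABB}, and in every genus, due to Bohr and Paternain \cite{BoP}. Asselle and Lange \cite[Question 1.3]{AL} asked whether several Zoll speeds restore rigidity, and where the threshold lies. Asselle and Benedetti \cite{AB2} posed the problem of determining exactly which sets of speeds force rigidity.

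The known answers concern speeds that approach an end of the admissible range. In genus at least two, Zoll speeds accumulating at the Ma\~n\'e critical speed force homogeneity \cite{AL}. At the other end there is the following theorem \cite[Theorem 1.9]{AB2}, which we shall use:
\begin{equation}\label{eq:AB}
\text{\it if there are Zoll speeds $r_n\to0$, then $(g,b)$ is homogeneous.}
\end{equation}
On the torus, \cite{AB2} also exhibits non-homogeneous systems with an unbounded sequence of Zoll speeds, and restricts such sequences for rotationally invariant systems. These results leave open even the case of a smooth system with a whole interval of Zoll speeds.

We begin with some properties of a single Zoll speed. A bar denotes the mean value over $M$, and
\[\Omega(s)^2:=\bar K+s^2\,\bar b^{\,2}.\]

\medskip

\noindent{\bf Proposition 1.} {\it Let $1/s$ be a Zoll speed. Then the trajectories are contractible, $\Omega(s)^2>0$, and $2\pi/\Omega(s)$ lies between the smallest and the largest length of a trajectory. Every non-trivial solution of the normal Jacobi equation is periodic and has exactly two zeros in each period.}

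\medskip

Contractibility and the positivity of $\Omega^2$ are known, see \cite{BK}, but we include proofs. The count of zeros says that the second variation along a trajectory is a Lorentzian quadratic form. Such a form satisfies a reversed Cauchy--Schwarz inequality, as in Hilbert's proof of Minkowski's inequality for mixed areas. We apply this inequality to the derivative of the trajectory with respect to the speed, and then average over $SM$ in the manner of Hopf \cite{H} and Green \cite{Gr}. The outcome is the following.

\medskip

\noindent{\bf Proposition A.} {\it Let $(g,b)$ be a magnetic system on a closed oriented surface of positive genus.
\begin{enumerate}
\item If the Zoll speeds accumulate at a point of $(0,\infty)$, then $(g,b)$ is homogeneous.
\item If the Zoll speeds are unbounded, then $(M,g)$ is a flat torus.
\end{enumerate}}

\medskip

It remains to understand fast particles on a flat torus $\R^2/\Lambda$. Suppose that $(x_1,x_2)$ are Cartesian coordinates in which the translations of $\Lambda$ change $x_2$ by multiples of some $\ell>0$. For $b_0\neq0$ and $0<\varepsilon<1$ put
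\begin{equation}\label{eq:kepler}
b=\frac{b_0}{1-\varepsilon\cos E},\qquad\text{where}\qquad E-\varepsilon\sin E=\frac{2\pi x_2}{\ell}.
\end{equation}
We call these {\it Kepler systems}, after the equation defining $E$. They are not new: up to normalization they are the examples of Asselle and Benedetti \cite{AB1,AB2}. Our main result says that there are no other exceptions. Let $\mathcal J$ be the set of positive zeros of the Bessel function $J_1$.

\medskip

\noindent{\bf Theorem B.} {\it A magnetic system on a closed oriented surface of positive genus has infinitely many Zoll speeds if and only if it is homogeneous with $b\ne0$, or it is a Kepler system on a flat torus. The set of Zoll speeds of the Kepler system \eqref{eq:kepler} is $\frac{\ell|b_0|}{2\pi}\mathcal J$.}

\medskip

No symmetry, analyticity or closeness to a homogeneous system is assumed. It follows that an infinite set of speeds fails to force homogeneity precisely when $M$ is a torus and the set lies in a multiple of $\mathcal J$. We do not treat finite sets of speeds, or the sphere.

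\section{Accumulation of Zoll speeds and proof of Proposition A}

Let $X$ be the geodesic vector field on $SM$, let $V$ generate the rotations of the fibres, and put $H=[V,X]$. The coframe $\alpha,\beta,\psi$ dual to $X,H,V$ satisfies
\[d\alpha=\psi\wedge\beta,\qquad d\beta=\alpha\wedge\psi,\qquad d\psi=-K\,\alpha\wedge\beta .\]
Functions and forms on $M$ are identified with their pull-backs, so that $\alpha\wedge\beta$ is the area form. Write $A$ for the area of $M$ and $\chi$ for its Euler characteristic. Thus $\bar K=2\pi\chi/A\le0$.

The flow $\varphi^s_t$ is generated by $F=X+sbV$, and this makes sense for all $s\in\R$. Put
\[\zeta:=\psi-sb\,\alpha,\qquad \omega:=d\alpha-sb\,\alpha\wedge\beta=\zeta\wedge\beta .\]
The form $\omega$ is closed and its kernel is spanned by $F$. Hence the flow preserves the volume form $\mu:=\alpha\wedge\omega$, which does not depend on $s$. We orient $SM$ by $\mu$; the total volume is $2\pi A$. Cartan's formula gives
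\begin{equation}\label{eq:lie}
\mathcal L_F\beta=\zeta,\qquad \mathcal L_F\zeta=-q\beta,\qquad q:=K+s^2b^2-s\,Hb .
\end{equation}
So if a vector $\xi(t)$ is transported by the flow, then $y=\beta(\xi)$ satisfies $\dot y=\zeta(\xi)$ and the {\it normal Jacobi equation}
\[\ddot y+qy=0 .\]
Since $Hb$ is odd on each fibre, the mean of $q$ over $SM$ is
\begin{equation}\label{eq:meanq}
\bar q=\bar K+s^2\,\overline{b^2}.
\end{equation}

In the next three lemmas $1/s$ is a Zoll speed. The orbits are then the fibres of a circle bundle $p:SM\to N$ over a closed surface, and the minimal period $T$ is a smooth function. The form $\omega$ descends to an area form on $N$, which we use to orient $N$. Denote its total area by $|N|$. For every 1-form $\theta$ on $SM$,
\begin{equation}\label{eq:fubini}
\int_{SM}\theta(F)\,\mu=\int_{SM}\theta\wedge\omega=\int_N\Big(\oint\theta\Big)\,\omega,
\end{equation}
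where $\oint$ denotes integration over an orbit.

\begin{lemma}\label{lemma:top}
Up to orientation, the orbits are homotopic to the fibres of $SM\to M$. In particular $\pi_1(N)$ and $\pi_1(M)$ are the same quotient of $\pi_1(SM)$.
\end{lemma}

\begin{proof}
Let $h$ and $v$ be the classes of an orbit and of a fibre. They are central in $\pi_1(SM)$, with quotients $\pi_1(N)$ and $\pi_1(M)$. We claim that $h$ is trivial in $\pi_1(M)$. In genus at least two this holds because $\pi_1(M)$ has trivial centre. On the torus, apply \eqref{eq:fubini} to a closed 1-form $\theta$ on $M$. The left side vanishes because $\theta(F)$ is odd on each fibre, and $\oint\theta$ is the same for all orbits, so $\oint\theta=0$.

Thus $h=v^k$. Since $SM$ is a closed aspherical 3-manifold, $\pi_1(SM)$ is not a surface group, and so $k\neq0$. Since $\pi_1(N)$ has no torsion, $k=\pm1$.
\end{proof}

Let $SN$ be the bundle of oriented tangent directions of $N$, and define
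\[G:SM\to SN,\qquad G(z):=\R_+\,dp(V_z).\]

\begin{lemma}\label{lemma:zeros}
The map $G$ sends each orbit onto a fibre of $SN$ by an orientation reversing diffeomorphism. Every non-trivial solution of the normal Jacobi equation is periodic, with exactly two zeros in each period.
\end{lemma}

\begin{proof}
Fix an orbit, and a vector $u\neq0$ tangent to $N$ at the corresponding point. Along the orbit we can write $u=dp(yH+\dot yV)$, where $y=\omega(dp(V),u)$ solves the Jacobi equation. All non-trivial solutions arise in this way, so they are periodic. When $G=\R_+u$ we have $y=0$ and $\dot y>0$. As $u$ is arbitrary, $G$ turns clockwise with non-zero speed at all times. It is therefore a covering map of some degree $m\geq1$, and $y$ has $2m$ zeros in each period. We must show that $m=1$.

Suppose that the genus is at least two, and let $e$ be the Euler number of $p$. The fibrewise covering $G$ gives $|\chi(N)|=m|e|$. The two fibrations of $SM$ show that the torsion of $H_1(SM;\Z)$ has order $|e|=|\chi|$, and $\chi(N)=\chi$ by Lemma \ref{lemma:top}. Hence $m=1$.

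On the torus we use the theorem of Giroux \cite{Gi} and Kanda \cite{K} that the contact structures
\[\xi_m=\ker(\cos m\theta\,dx_2-\sin m\theta\,dx_1),\qquad m\geq1,\]
on $\R^2/\Z^2\times\R/2\pi\Z$ are pairwise non-diffeomorphic. The canonical contact structure on the bundle of oriented directions of a torus is $\xi_1$. On $SM$ this structure is $\ker\beta=\operatorname{span}(F,V)$, which is also the pull-back by $G$ of the canonical structure of $SN$. Now $\pi_1(SM)$ has index $m$ in $\pi_1(SN)=\Z^3$, so it contains $m\Z^3$. The cover corresponding to $m\Z^3$, viewed as a cover of $SN$, carries the structure $\xi_m$. But $m\Z^3$ contains $h=v^{\pm1}$, so the same cover is $SM'$ for a finite cover $M'$ of $M$, and it carries $\xi_1$. Hence $m=1$.
\end{proof}

\begin{lemma}\label{lemma:area}
We have $|N|^2=A^2\,\Omega(s)^2$, and the mean of $T$ over $(N,\omega)$ is $2\pi/\Omega(s)$.
\end{lemma}

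\begin{proof}
On the torus, the classes of $\omega/|N|$ and $\alpha\wedge\beta/A$ are Poincar\'e dual, up to sign, to the non-zero class $h=\pm v$. Since $\omega$ is cohomologous to $-s\bar b\,\alpha\wedge\beta$, we get $|N|=sA|\bar b|$.

In higher genus choose a 1-form $a$ on $M$ with $da=(b-\bar bK/\bar K)\,\alpha\wedge\beta$. Then $\lambda=\alpha+s(\bar b/\bar K)\psi-sa$ is a primitive of $\omega$, and
\[\int_{SM}\lambda\wedge\omega=2\pi A\Big(1+\frac{s^2\bar b^{\,2}}{\bar K}\Big)=\frac{A^2\Omega(s)^2}{\chi}.\]
Next choose a connection form $\psi'$ on $SN$, with integral $2\pi$ over the fibres, such that $d\psi'=-2\pi\chi\,\omega/|N|$. Then $\lambda'=-\frac{|N|}{2\pi\chi}G^*\psi'$ is another primitive of $\omega$. Lemma \ref{lemma:zeros} gives $\oint\lambda'=|N|/\chi$, so that $\int\lambda'\wedge\omega=|N|^2/\chi$. The two integrals agree, because $\lambda-\lambda'$ is closed and $\omega$ is exact.

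The last assertion follows from \eqref{eq:fubini} with $\theta=\alpha$.
\end{proof}

These three lemmas prove Proposition 1. Given an orbit with period $T$, consider the symmetric bilinear form
\[B(f_1,f_2):=\int_0^T(qf_1f_2-\dot f_1\dot f_2)\,dt\]
on smooth $T$-periodic functions. The periodic eigenvalues of $-d^2/dt^2-q$ satisfy $\lambda_0<\lambda_1\le\lambda_2<\lambda_3\le\lambda_4<\cdots$. An eigenfunction of $\lambda_0$ has no zeros, and those of $\lambda_{2j-1}$ and $\lambda_{2j}$ have $2j$ zeros in each period \cite[Chapter 8, Theorem 3.1]{CL}. At a Zoll speed, with $T$ the minimal period, Lemma \ref{lemma:zeros} therefore gives $\lambda_1=\lambda_2=0$. Consequently
\begin{equation}\label{eq:index}
\text{\it $B$ is not positive definite on any two-dimensional subspace.}
\end{equation}
In particular there are no two functions $f_1,f_2$ with disjoint supports such that $B(f_1,f_1)>0$ and $B(f_2,f_2)>0$.

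For the rest of this section, $1/s_n$ are Zoll speeds with $s_n\to s_0\in[0,\infty)$ and $s_n\neq s_0$. We denote their minimal period functions by $T_n$. The limit flow need not be periodic, and we distinguish two cases. The first is handled by a variant of Hopf's argument \cite{H}; compare \cite{AL}.

\begin{lemma}\label{lemma:long}
Suppose that $\min T_n\to\infty$. If $s_0>0$, then $(g,b)$ is homogeneous. If $s_0=0$, then $K\equiv0$.
\end{lemma}

\begin{proof}
We first show that at $s=s_0$
\begin{equation}\label{eq:noconj}
\int_0^L\big(q(\varphi_tz)f^2-\dot f^2\big)\,dt\le0
\end{equation}
for all $z\in SM$, $L>0$ and $f\in C_c^\infty(0,L)$. Otherwise there are $L$, $f$ and a non-empty open set $U$ such that the corresponding integral for $s_n$ is positive for all $z\in U$ and all large $n$. By \eqref{eq:index}, any two times at which an orbit of $\varphi^{s_n}$ is in $U$ have distance less than $L$ in $\R/T_n\Z$. So the orbit spends time at most $2L$ in $U$ during a period. It follows that $\mu(U)\le 2\pi A\cdot 2L/\min T_n\to0$, which is absurd.

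Fix $\rho\in C_c^\infty(0,1)$ with $\int\rho^2=1$, and let $w\in C^\infty(SM)$. Insert $f(t)=\rho(t/L)\,w(\varphi_tz)$ in \eqref{eq:noconj}, integrate over $z$, divide by $L$ and let $L\to\infty$. The result is
\begin{equation}\label{eq:hopf}
\int_{SM}qw^2\,\mu\le\int_{SM}(Fw)^2\,\mu .
\end{equation}
Taking $w=1$ gives $\bar K+s_0^2\,\overline{b^2}\le0$, whereas $\bar K+s_0^2\,\bar b^{\,2}\ge0$ by Proposition 1. Hence $\bar q=0$ and $s_0b$ is constant. Thus $w=1$ gives equality in \eqref{eq:hopf}, and varying $w$ we find $q\equiv0$. This says that $K=-s_0^2b^2$.
\end{proof}

In the second case we show that all the orbits survive in the limit, and that their periods can be differentiated with respect to $s$.

\begin{lemma}\label{lemma:short}
Suppose that $\min T_n$ does not tend to infinity. Then $\Omega(s_0)^2>0$. Put $\Omega=\Omega(s_0)$ and $T=2\pi/\Omega$. Every orbit of $\varphi^{s_0}$ is $T$-periodic and satisfies \eqref{eq:index}, and along it there is a $T$-periodic function $y$ with
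\begin{equation}\label{eq:y}
\ddot y+qy=b,\qquad \int_0^Tby\,dt=\frac{T\,\bar b^{\,2}}{\Omega^2}>0 .
\end{equation}
\end{lemma}

\begin{proof}
The $T_n$ have a common positive lower bound, because the vector fields converge smoothly to one without zeros. After passing to a subsequence we can therefore choose $T>0$ such that
\[P:=\{z\in SM:\ \text{there are $z_n\to z$ with $T_n(z_n)\to T$}\}\]
is non-empty. This set is closed, and its points are $T$-periodic for $\varphi^{s_0}$. We will show that it is open.

Let $z_0\in P$, and let $k$ be a function near $z_0$ with $Fk>0$ at $s=s_0$. By the implicit function theorem there are $\delta>0$, an open interval $I\ni s_0$ and a ball $U\ni z_0$ with the following property. For $(s,z)\in I\times U$, the equation $k(\varphi^s_tz)=k(z)$ has exactly one solution $t=\tau(s,z)$ with $|t-T|<\delta$, and $\tau$ is smooth. For large $n$ the set $\{z\in U:|T_n(z)-T|<\delta\}$ is non-empty and open. It coincides with $\{z\in U:T_n(z)=\tau(s_n,z)\}$, which is closed in $U$. Hence
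\begin{equation}\label{eq:tau}
T_n=\tau(s_n,\cdot)\quad\text{on $U$, for all large $n$.}
\end{equation}

Define $\Gamma:[0,1]\times I\times U\to SM$ by $\Gamma_u(s,z)=\varphi^s_{u\tau(s,z)}(z)$. By \eqref{eq:tau}, $\Gamma_1=\Gamma_0$ on the hypersurfaces $\{s_n\}\times U$. So these two maps agree to infinite order along $\{s_0\}\times U$. For forms on $I\times U$, write $\sim$ for equality to infinite order along $\{s_0\}\times U$. If $\eta$ is a form on $SM$ and $\mathcal I\eta:=\int_0^1\iota_{\partial_u}\Gamma^*\eta\,du$, then
\[d\,\mathcal I\eta+\mathcal I\,d\eta=\Gamma_1^*\eta-\Gamma_0^*\eta\sim0 .\]
Put $\vartheta:=\mathcal I(b\,\alpha\wedge\beta)$. The form $b\,\alpha\wedge\beta$ is closed. Moreover $\mathcal I\alpha=\tau$, and $\mathcal I\,d\alpha=s\vartheta$ because $\iota_F\omega=0$. Therefore
\begin{equation}\label{eq:flat}
d\vartheta\sim0,\qquad d\tau+s\vartheta\sim0 .
\end{equation}
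Differentiating the second relation gives $ds\wedge\vartheta\sim0$, and hence $ds\wedge d\tau\sim0$. In other words, the derivative of $\tau$ with respect to $z$ vanishes to infinite order at $s=s_0$. In particular $\tau(s_0,\cdot)\equiv T$, and \eqref{eq:tau} shows that $U\subset P$. Thus $P=SM$. Property \eqref{eq:index} passes to the limit, since positive definiteness on a fixed plane is an open condition.

We have also shown that every point has a neighbourhood on which the oscillation of $T_n$ is $O(|s_n-s_0|^2)$. Since $SM$ is compact and connected, the same bound holds on $SM$. By Proposition 1,
\[\tau(s_n,z)=\frac{2\pi}{\Omega(s_n)}+O(|s_n-s_0|^2).\]
It follows that $\Omega(s_0)=2\pi/T>0$. As $\bar K\le0$, this implies $s_0\bar b\neq0$. It also follows that
\begin{equation}\label{eq:dtau}
\partial_s\tau(s_0,z)=\frac{d}{ds}\Big|_{s=s_0}\frac{2\pi}{\Omega(s)}=-\frac{s_0T\,\bar b^{\,2}}{\Omega^2}.
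\end{equation}

Finally let $\xi(t)=\partial_s|_{s=s_0}\varphi_t^s(z)$ and $y=\beta(\xi)$. Since $\partial_sF=bV$, the identities \eqref{eq:lie} give $\dot y=\zeta(\xi)$ and $\ddot y+qy=b$. We have $\xi(0)=0$, and $\xi(T)$ is a multiple of $F$ because $\partial_s\Gamma_1=\partial_s\Gamma_0=0$ at $s_0$. So $y$ and $\dot y$ vanish at $0$ and at $T$, and $y$ is $T$-periodic. By definition $\vartheta(\partial_s)=\int_0^Tby\,dt$ at $s=s_0$. The value of this integral now follows from \eqref{eq:flat} and \eqref{eq:dtau}.
\end{proof}

\begin{lemma}\label{lemma:rigid}
If $\min T_n$ does not tend to infinity, then $s_0>0$ and $(g,b)$ is homogeneous.
\end{lemma}

\begin{proof}
We have just seen that $s_0>0$. Fix an orbit of $\varphi^{s_0}$ and take $y$ as in \eqref{eq:y}. Integration by parts gives $B(y,f)=\int_0^Tbf\,dt$ for every periodic $f$. In particular $B(y,y)=T\bar b^{\,2}/\Omega^2>0$. By \eqref{eq:index} the Gram determinant of $1$ and $y$ is not positive. Combining this with the ordinary Cauchy--Schwarz inequality, we obtain
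\begin{equation}\label{eq:chain}
T\int_0^Tb^2\,dt\ \ge\ \Big(\int_0^Tb\,dt\Big)^2\ \ge\ B(y,y)B(1,1)=\frac{T\,\bar b^{\,2}}{\Omega^2}\int_0^Tq\,dt .
\end{equation}
Average the difference between the two ends over all initial points in $SM$. By \eqref{eq:meanq} the result is
\begin{equation}\label{eq:variance}
T^2\Big(\overline{b^2}-\frac{\bar b^{\,2}}{\Omega^2}\big(\bar K+s_0^2\,\overline{b^2}\big)\Big)=\frac{T^2}{\Omega^2}\,\bar K\,\big(\overline{b^2}-\bar b^{\,2}\big)\le0 .
\end{equation}
So equality holds throughout \eqref{eq:chain} on every orbit. The first equality says that $b$ is constant along every trajectory, and hence constant on $M$. The second then says that $\int_0^Tq\,dt=T\Omega^2$.

Put $f=1-\Omega^2y/b$. Then $B(f,y)=0$ and $B(f,f)=0$. By \eqref{eq:index}, $B$ is negative semidefinite on the $B$-orthogonal complement of $y$, so $f$ lies in the kernel of $B$. This means that $0=\ddot f+qf=q-\Omega^2$. Hence $K=q-s_0^2b^2$ is constant.
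\end{proof}

Proposition A follows from Lemmas \ref{lemma:long} and \ref{lemma:rigid}: its first item is the case $s_0>0$ and its second is the case $s_0=0$.

\begin{remark}{\rm The sign of the Euler characteristic is decisive in \eqref{eq:variance}. When $\bar K>0$ the averaged inequality holds for every $b$, so this argument does not extend to the sphere.}
\end{remark}

\section{Fast particles on flat tori and proof of Theorem B}

In this section $M=\R^2/\Lambda$ is flat. In positively oriented Cartesian coordinates, with $\theta$ the angle of the velocity, the equations of motion are
\begin{equation}\label{eq:motion}
\dot x_1=\cos\theta,\qquad\dot x_2=\sin\theta,\qquad\dot\theta=s\,b(x_1,x_2).
\end{equation}
When $s$ is small a trajectory turns slowly. We will see that it can be focused whenever its direction is perpendicular to a frequency of $b$. Property \eqref{eq:index} allows this to happen only once in each period, and the topology of $N$ will then force all the frequencies to be parallel.

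The focusing comes from the following fact about Newton's equation. It is in the spirit of the Hopf-type theorems of \cite{BiP}.

\begin{lemma}\label{lemma:newton}
Let $a$ be a smooth non-constant periodic function on $\R$. Denote by $x(u;c)$ the solution of $x''=a(x)$ with $x(0)=c$ and $x'(0)=0$. Then there are $c\in\R$ and $\phi\in C_c^\infty(\R)$ such that
\begin{equation}\label{eq:phi}
\int_\R\big(-a'(x(u;c))\,\phi^2-\phi'^2\big)\,du>0 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then for every $c$, a non-trivial solution of $Y''=a'(x(u;c))Y$ has at most one zero. The solution $\partial x/\partial c$ is even in $u$ and equals $1$ at $u=0$, so it is positive. Thus $c\mapsto x(u;c)$ is increasing for every $u$. Also, if $a(c)\neq0$, the solution $x'$ vanishes only at $u=0$. Let $W$ be a primitive of $a$, so that $x'^2=2(W(x)-W(c))$.

Assume first that $a$ has a zero. Then every $x(\cdot\,;c)$ is confined between two constant solutions. By Sard's theorem we may choose $c$ so that $W(c)$ is a regular value of $W$. For $u>0$ the solution is monotone and bounded, so it converges to a point $x_\infty$, and necessarily $W(x_\infty)=W(c)$ and $a(x_\infty)=0$. This is a contradiction.

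So $a$ has no zeros, and after a reflection we may take $a>0$. In the coordinate $\eta=W(x)$ we have $dx/d\eta=\kappa+\rho(\eta)$, where $\kappa$ is constant and $\rho$ is periodic with mean zero. The solution that starts from rest at $\eta$ reaches the level $R>\eta$ at time
\[\kappa\sqrt{2(R-\eta)}+\int_0^{R-\eta}\frac{\rho(\eta+v)}{\sqrt{2v}}\,dv .\]
This is a decreasing function of $\eta$, because the solutions do not overtake each other. Compare its values at two fixed points and let $R\to\infty$. We find that
\[\Psi(\eta):=\int_0^\infty\frac{\rho(\eta+v)}{\sqrt{2v}}\,dv\]
is non-increasing; the integral converges uniformly in $\eta$ since $\rho$ has a bounded primitive. Being periodic, $\Psi$ is constant. But its Fourier coefficient at a frequency $k\neq0$ is that of $\rho$ multiplied by $\int_0^\infty e^{ikv}(2v)^{-1/2}dv\neq0$. Hence $\rho=0$ and $a$ is constant, again a contradiction.
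\end{proof}

Call a unit vector $e$ {\it resonant} if it is perpendicular to a non-zero frequency that occurs in the Fourier series of $b$. The lines parallel to a resonant vector are closed in $M$.

\begin{lemma}\label{lemma:focus}
Let $e$ be resonant. There are a closed line $C\subset M$ parallel to $e$, a number $L>0$ and $\phi\in C_c^\infty(-L,L)$ with the following property. If $s>0$ is small enough and $f(t)=\phi(\sqrt s\,t)$, then
\[\int_\R(qf^2-\dot f^2)\,dt>0\]
along every trajectory that is on $C$ with velocity $e$ at time zero.
\end{lemma}

\begin{proof}
Choose coordinates with $e=(1,0)$, and let $a(x_2)$ be the mean of $b$ with respect to $x_1$. It is periodic, and it is non-constant because $e$ is resonant. Take $c$ and $\phi$ from Lemma \ref{lemma:newton}, choose $L$ accordingly, and let $C=\{x_2=c\}$. In terms of $u=\sqrt s\,t$ and $w=\theta/\sqrt s$, the equations \eqref{eq:motion} become
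\[w'=b,\qquad x_2'=w+O(s),\qquad x_1'=s^{-1/2}+O(\sqrt s).\]
Here and below, the estimates are uniform in $|u|\le L$ and in the starting point on $C$.

Let $h$ be a smooth function that is periodic in $x_1$ with mean zero. Then $h=\partial_1k$ with $k$ periodic in $x_1$, and along the trajectory $dk/du=h/\sqrt s+O(1)$. Hence
\begin{equation}\label{eq:average}
\int_0^uh(x_1,x_2)\,du=O(\sqrt s).
\end{equation}
Taking $h=b-a$ gives $w=\int_0^ua(x_2)\,du+O(\sqrt s)$. By Gronwall's inequality, $x_2=x(u;c)+O(\sqrt s)$. Next,
\[q/s=sb^2+\sin\theta\,\partial_1b-\cos\theta\,\partial_2b=-\partial_2b+O(\sqrt s).\]
Using \eqref{eq:average} with $h=\partial_2b-a'$ and integrating by parts, we obtain
\[\frac1{\sqrt s}\int_\R(qf^2-\dot f^2)\,dt=\int_\R\big(-a'(x(u;c))\,\phi^2-\phi'^2\big)\,du+O(\sqrt s).\]
By \eqref{eq:phi} this is positive for small $s$.
\end{proof}

\begin{lemma}\label{lemma:onevar}
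If the Zoll speeds are unbounded, then $b$ depends only on $x_2$ in suitable Cartesian coordinates.
\end{lemma}

\begin{proof}
Otherwise there are linearly independent resonant vectors $e_1,e_2$. Let $C_i$, $L_i$, $\phi_i$ be given by Lemma \ref{lemma:focus}, and let $1/s$ be a large Zoll speed. By Lemma \ref{lemma:top} the orbit space $N$ is a torus, and the loops $C_i\times\{e_i\}\subset SM$ project to loops in $N$ with linearly independent homology classes. Two such loops must intersect. So there is an orbit that passes through $C_1\times\{e_1\}$ at some time $t_1$, and through $C_2\times\{e_2\}$ at some time $t_2$.

On the interval $|t-t_i|\le L_i/\sqrt s$ the velocity stays within $O(\sqrt s)$ of $e_i$. For small $s$ these two intervals are therefore disjoint modulo the period $T$, and in particular each is shorter than $T$. The functions $f_i(t)=\phi_i(\sqrt s\,(t-t_i))$ on $\R/T\Z$ have disjoint supports and satisfy $B(f_i,f_i)>0$. This contradicts \eqref{eq:index}.
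\end{proof}

We are left with a non-constant field $b=b(x_2)$, with minimal period $\ell$ say. Suppose that it has a Zoll speed. A zero of $b$ would give a non-contractible closed trajectory parallel to the $x_1$-axis, so $b$ has no zeros. Reversing time changes the sign of $b$, and we may take $b>0$. We now recall the computation of \cite{AB1} that brings in the Bessel function. Introduce the variable $E$, up to an additive constant, by
\[dE=\frac{2\pi}{\ell\,\bar b}\,b\,dx_2,\qquad\text{and write}\qquad \frac{\bar b}{b}=\rho(E)=\sum_{k\in\Z}\rho_ke^{ikE}.\]
The function $\rho$ is positive, with minimal period $2\pi$ and $\rho_0=1$. Put $\nu=2\pi/(s\ell\bar b)$. By \eqref{eq:motion}, $I=E+\nu\cos\theta$ is constant along trajectories in $\R^2$. Hence $x_2$ returns to its initial value when $\theta$ increases by $2\pi$, while $x_1$ changes by
\[\frac1{s\bar b}\int_0^{2\pi}\rho(I-\nu\cos\theta)\cos\theta\,d\theta=-\frac{2\pi i}{s\bar b}\sum_{k\in\Z}\rho_kJ_1(k\nu)\,e^{ikI}.\]
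At a Zoll speed this vanishes for all $I$, because the trajectories are contractible. Conversely, if it vanishes for all $I$, then the flow parametrized by $\theta$ is a free circle action. Thus
\begin{equation}\label{eq:bessel}
\text{$1/s$ is a Zoll speed}\quad\Longleftrightarrow\quad\rho_kJ_1(k\nu)=0\ \text{ for all $k\geq1$}.
\end{equation}

\begin{lemma}\label{lemma:mcmahon}
For integers $1\le k<l$, the set of $\nu>0$ with $J_1(k\nu)=J_1(l\nu)=0$ is bounded.
\end{lemma}

\begin{proof}
By McMahon's expansion \cite[\S15.53]{W}, for $j\in\mathcal J$ the number $j+\frac{3}{8j}$ lies within $O(j^{-3})$ of $\frac\pi4+\pi\Z$. So if $k\nu$ and $l\nu$ both belong to $\mathcal J$, then
\[l\Big(k\nu+\frac3{8k\nu}\Big)-k\Big(l\nu+\frac3{8l\nu}\Big)=\frac{3(l^2-k^2)}{8kl\nu}\]
lies within $O(\nu^{-3})$ of $\frac\pi4\Z$. This is impossible for large $\nu$.
\end{proof}

Suppose that the Zoll speeds of $b(x_2)$ are unbounded. By \eqref{eq:bessel} and Lemma \ref{lemma:mcmahon}, there is only one $k\geq1$ with $\rho_k\neq0$, and $k=1$ because $\rho$ has minimal period $2\pi$. After a shift of $E$ we have $\rho=1-\varepsilon\cos E$, with $0<\varepsilon<1$. Since $2\pi\,dx_2/\ell=\rho\,dE$, a shift of $x_2$ puts $b$ in the form \eqref{eq:kepler}, with $b_0=\bar b$. Conversely, for a Kepler system \eqref{eq:bessel} reduces to $\nu\in\mathcal J$.

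Finally, let $(g,b)$ be any magnetic system in positive genus with infinitely many Zoll speeds. These accumulate at $0$, at a point of $(0,\infty)$, or at infinity. In the first two cases the system is homogeneous, by \eqref{eq:AB} and Proposition A respectively. In the third case $M$ is a flat torus by Proposition A. Lemma \ref{lemma:onevar} and the discussion above then show that the system is homogeneous or Kepler. In every case $\bar b\ne0$ by Proposition 1. This proves

\medskip

\noindent{\bf Theorem B.} {\it A magnetic system on a closed oriented surface of positive genus has infinitely many Zoll speeds if and only if it is homogeneous with $b\ne0$, or it is a Kepler system on a flat torus. The set of Zoll speeds of the Kepler system \eqref{eq:kepler} is $\frac{\ell|b_0|}{2\pi}\mathcal J$.}

\medskip

In higher genus there are no exceptional systems, and we obtain

\begin{corollary}
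A non-homogeneous magnetic system on a closed oriented surface of genus at least two has only finitely many Zoll speeds.
\end{corollary}

In the terminology of \cite{AB2}, magnetic systems on $M$ are {\it Zoll-rigid} at a set $R\subset(0,\infty)$ if every system for which all the speeds in $R$ are Zoll is homogeneous. Since $\ell|b_0|$ can take any positive value, Theorem B decides this for every infinite set.

\begin{corollary}
Let $M$ have positive genus and let $R\subset(0,\infty)$ be infinite. Magnetic systems on $M$ fail to be Zoll-rigid at $R$ if and only if $M$ is a torus and $R\subset c\,\mathcal J$ for some $c>0$.
\end{corollary}

\end{document}
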